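\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\Om}{\Omega}
\newcommand{\pa}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf 1}
\newcommand{\cE}{\mathcal E}
\newcommand{\cD}{\mathcal D}
\newcommand{\cB}{\mathcal B}
\newcommand{\cN}{\mathcal N}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\curl}{\operatorname{curl}}
\renewcommand{\Re}{\operatorname{Re}}

\title{On the regularity of optimal slip patterns\\ for the Stokes operator}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the periodic slip/no-slip patterns that maximize the effective slip of a Stokes flow. For every lattice, flow direction and area fraction, we show that optimal patterns exist, that they have neither corners nor cusps, and that their boundary is $C^{1,\alpha}$ outside a closed, relatively porous set. No regularity is assumed a priori. The proof rests on an $\eps$-regularity theorem for nonlocal Bernoulli systems without maximum principle, valid in all dimensions $n\geq2$ and for all orders $2s\in(0,2)$, and on a sharp matrix-weighted inequality for the Stokes Dirichlet-to-Neumann operator.
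\end{abstract}

\section{Introduction}

A liquid flowing over a superhydrophobic wall slips on one part of it and sticks to the rest. The standard model is the Stokes system for the velocity $\mathbf u=(\mathbf u',\mathbf u_3)$,
\begin{equation}\label{stokes}
\begin{gathered}
-\Delta \mathbf u+\nabla \pi=0,\quad \dv \mathbf u=0\quad\text{in }\{z>0\},\qquad \pa_z\mathbf u'\to e\ \text{ as }z\to\infty,\\
\mathbf u_3=0\ \text{ on }\{z=0\},\qquad \pa_z\mathbf u'=0\ \text{ on }\Om,\qquad \mathbf u'=0\ \text{ on }\Om^c .
\end{gathered}
\end{equation}
Here $e\in\R^2$ is a unit vector, and the slip pattern $\Om$ is a measurable subset of a flat torus $\T$. A Fourier computation reduces \eqref{stokes} to a fractional system for the slip velocity $v_\Om=\mathbf u'|_{z=0}$:
\begin{equation}\label{dtn}
Av_\Om=e\ \text{ in }\Om,\qquad v_\Om=0\ \text{ in }\Om^c,\qquad A(\xi)=|\xi|\,I+\frac{\xi\otimes\xi}{|\xi|}.
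\end{equation}
Precisely, $v_\Om$ is the minimizer in
\[
J(\Om):=\inf\Big\{\tfrac12\langle Av,v\rangle-\int_\T e\cdot v\ :\ v\in H^{1/2}(\T,\R^2),\ v=0\text{ a.e. in }\Om^c\Big\}.
\]
The effective slip length equals $-2J(\Om)/|\T|$. The design problem is therefore
\begin{equation}\label{pb}
\text{minimize }J(\Om)\text{ among measurable sets with }|\Om|=m,\qquad 0<m<|\T|.
\end{equation}

Problem \eqref{pb} was raised by Dalibard and G\'erard-Varet \cite{DG}, who left it open. They replaced $A$ by $(-\Delta)^{1/2}$ and $\T$ by $\R^2$, and they assumed that the optimal set is smooth. We keep the Stokes operator and the periodicity, and we ask whether optimal sets are smooth. For scalar operators, such a question is answered in two steps:
\begin{enumerate}
\item Flat free boundaries are shown to be smooth, by means of barriers and Harnack inequalities.
\item Flat points are produced, by comparison or by a monotonicity formula.
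\end{enumerate}
System \eqref{dtn} is coupled at leading order. It has no maximum principle, and no monotonicity formula is known for it. Both steps have to be carried out by other means.

The first step works for a large class of systems. Let $n\ge2$, $p\geq1$, $0<s<1$, and
\begin{equation}\label{class}
A(\xi)=\int_{S^{n-1}}|\theta\cdot\xi|^{2s}a(\theta)\,d\theta,\qquad E(\phi):=\langle A\phi,\phi\rangle .
\end{equation}
We assume that $a$ is even and real analytic, that its values are nonnegative symmetric $p\times p$ matrices, and that $\int a$ is positive definite. The operator \eqref{dtn} corresponds to $n=p=2$, $s=\frac12$ and $a=\frac34\theta\otimes\theta$. We set
\[
\|v\|_*:=\int\frac{|v(x)|\,dx}{(1+|x|)^{n+2s}},\qquad \Om_v:=\{v\neq0\},\qquad V_v(\phi):=\int\big(\one_{\Om_{v+\phi}}-\one_{\Om_v}\big).
\]
Let $v\in H^s_{\rm loc}(\R^n,\R^p)$ with $\|v\|_*<\infty$. We call $v$ a \emph{quasi-minimizer} in an open set $D$ if there exist $f\in C^1(D)$ and $\omega,\sigma,r_0>0$ such that
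\begin{equation}\label{qm}
2\langle Av-f,\phi\rangle+E(\phi)+V_v(\phi)\ \ge\ -\omega r^\sigma\big(E(\phi)+|V_v(\phi)|\big)
\end{equation}
for all $\phi\in H^s$ supported in a ball $B_r\Subset D$ with $r\le r_0$. If \eqref{qm} holds in all balls of $\R^n$ with $f=0$ and $\omega=0$, we call $v$ a \emph{global minimizer}. The \emph{half-space solutions} are the functions
\[
U(x)=b\,\frac{(x\cdot\nu-c)_+^s}{\Gamma(1+s)},\qquad |\nu|=1,\quad c\in\R,\quad A(\nu)b\cdot b=1.
\]
Finally, we write $v_{x,r}:=r^{-s}v(x+r\,\cdot)$.

\begin{theorem}\label{th:flat}
Let $A$ be as in \eqref{class}, and let $v$ be a quasi-minimizer in $D$. Then $v\in C^s_{\rm loc}(D)$, and for every compact $D'\subset D$ there is $\eps_0>0$ with the following property. Let $x_0\in\pa\Om_v\cap D'$ and $r\le\eps_0$, and suppose that $|v_{x_0,r}-U|\le\eps_0$ in $B_1$ for some half-space solution $U$. Then, near $x_0$:
\begin{enumerate}
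\item $\Om_v$ is a $C^{1,\alpha}$ domain, for all $\alpha<\min(s,\sigma/2)$.
\item At each $x\in\pa\Om_v$ there is a half-space solution $U_x$ such that $v(y)=U_x(y)+o(|y-x|^s)$.
\end{enumerate}
\end{theorem}

The second step is specific to the Stokes operator.

\begin{theorem}\label{th:side}
Let $A$ be given by \eqref{dtn}. Let $u\in H^{1/2}_{\rm loc}(\R^2,\R^2)$ satisfy $[u]_{C^{1/2}(\R^2)}<\infty$, $u(0)=0$ and $Au=0$ in $\Om_u$. Suppose that
\[
\text{\rm(a)}\quad u=0\ \text{ in }\{x_2<0\},\qquad\text{or}\qquad\text{\rm(b)}\quad Au=0\ \text{ in }\{x_2>0\}.
\]
Then every limit point of $u_{0,r}$ as $r\to0$ has the form $b\,(x_2)_+^{1/2}$ with $b\in\R^2$.
\end{theorem}

From these two theorems we deduce our main result.

\begin{theorem}\label{th:main}
For all $\T$, $e$ and $m$, problem \eqref{pb} has a solution. Every solution $\Om$ has the following properties.
\begin{enumerate}
\item The velocity $v=v_\Om$ belongs to $C^{1/2}(\T)$. Up to a null set, which we discard, $\Om$ is the open set $\{v\ne0\}$.
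\item There is a closed set $\Sigma\subset\pa\Om$ away from which $\Om$ is a $C^{1,\alpha}$ domain, for all $\alpha<1/2$. On $\pa\Om\setminus\Sigma$, with $\nu$ the inner normal, the limit $\pa_\nu^{1/2}v(x):=\lim_{t\to0^+}t^{-1/2}v(x+t\nu)$ exists, and
\begin{equation}\label{opt}
|\pa_\nu^{1/2}v|^2+(\nu\cdot\pa_\nu^{1/2}v)^2\quad\text{is a positive constant.}
\end{equation}
\item A point $x\in\pa\Om$ lies outside $\Sigma$ as soon as there is a half-plane $\Pi$, with $x\in\pa\Pi$, such that $\Pi\cap\Om$ or $\Pi\setminus\Om$ has lower density zero at $x$.
\item $\Sigma$ is porous in $\pa\Om$: there is $c>0$ such that, for all $x\in\pa\Om$ and $r\le c$, some $y\in\pa\Om\cap B_r(x)$ satisfies $B_{cr}(y)\cap\Sigma=\emptyset$. If $\Om$ has finite perimeter, then $\Sigma$ has zero length.
\end{enumerate}
\end{theorem}

Some comments are in order. By item 3, an optimal pattern is regular wherever a disc touches its boundary, from either side. It has no cusp and no corner, convex or reentrant. By contrast, Pironneau's body of least Stokes drag \cite{Pi} has conical tips. Relation \eqref{opt} is the vectorial counterpart of the overdetermined condition of \cite{DG}.

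Theorem \ref{th:main} is a partial regularity result. We do not prove that $\Sigma$ is empty, nor that $\Om$ has finite perimeter, and we do not identify the optimal shapes.

We now situate these results in the literature. The slip of stripes was computed by Philip \cite{Ph}. Bounds for thin channels are given in \cite{FBV}, and given patterns are compared asymptotically in \cite{BDG}. We know of no earlier regularity result for \eqref{pb}.

The regularity theory for Bernoulli problems goes back to Alt and Caffarelli \cite{AC} and, for the fractional laplacian, to \cite{CRS,DR}. The closest work to ours is that of Ros-Oton and Weidner \cite{RW} on general \emph{scalar} kernels. They prove that flat free boundaries are $C^{1,\alpha}$, that regular points are dense, and that in the plane all points are regular. Their method uses the comparison principle. De Silva and Tortone \cite{DT} and Tortone \cite{To} treat vector-valued functions, but there the operator acts on each component separately, which permits a reduction to the scalar theory. For \emph{local} problems without maximum principle, De Philippis, Hirsch and Nahon \cite{DHN} recently obtained the optimal regularity of the solution, and Lamboley and Nahon \cite{LN} described the free boundary of a planar fourth order problem.

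Some of our tools have classical sources. Weighted positivity as a substitute for the maximum principle is an idea of Maz'ya; see \cite{LM} for the Lam\'e system. Our weight is suggested by the multiplier with which Kozlov, Maz'ya and Schwab \cite{KMS} symmetrize the Stokes pencil in a cone. For shear cracks, the linearized problem of Section \ref{sec:flat} was studied by Gao and Rice \cite{GR}. Green's formulas like \eqref{green} are found in \cite{Gr}.

The paper is organized as follows. Section \ref{sec:prelim} gathers basic facts on $A$ and on quasi-minimizers. Theorems \ref{th:flat}, \ref{th:side} and \ref{th:main} are proved in Sections \ref{sec:flat}, \ref{sec:side} and \ref{sec:main}, respectively.

\section{Preliminaries}\label{sec:prelim}

\subsection{Reminders on the operator $A$}

The symbol \eqref{class} is even, smooth and positive definite away from $0$. Hence $E(\phi)\simeq\|\phi\|_{\dot H^s}^2$, and the usual interior elliptic estimates hold, with tails measured by $\|\cdot\|_*$. With $K(z)=c_s\,a(z/|z|)|z|^{-n-2s}$, one has
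\[
\langle Au,\phi\rangle=\frac12\iint(u(x)-u(y))\cdot K(x-y)(\phi(x)-\phi(y))\,dx\,dy .
\]
For a scalar cut-off $\eta$, this gives
\begin{equation}\label{loc}
E(\eta u)=\langle Au,\eta^2u\rangle+R_\eta(u),\qquad R_\eta(u)=\frac12\iint(\eta(x)-\eta(y))^2\,u(x)\cdot K(x-y)u(y)\,dx\,dy .
\end{equation}
If $\eta$ is supported in $B_R$, then
\begin{equation}\label{rem}
|R_\eta(u)|\le C_R\|\eta\|_{C^1}^2\|u\|_{L^\infty(B_R)}\|u\|_* .
\end{equation}

We write $x=(x',x_n)$, $H=\{x_n>0\}$, $S^+=S^{n-1}\cap H$, $A_0=A(e_n)$ and $A_j=\pa_jA(e_n)$. The Marchaud derivative
\[
\pa^s_\theta u(x)=\frac{s}{\Gamma(1-s)}\int_0^\infty\frac{u(x)-u(x-t\theta)}{t^{1+s}}\,dt
\]
has symbol $(i\theta\cdot\xi)^s$, so that
\begin{equation}\label{lines}
A=2\int_{S^+}\pa^s_{-\theta}\,a(\theta)\,\pa^s_\theta\,d\theta .
\end{equation}
For $U=b(x_n)_+^s/\Gamma(1+s)$, one finds
\begin{equation}\label{AU}
\pa_\theta^sU=\theta_n^s\,b\,\one_H\quad(\theta\in S^+),\qquad AU=-\frac{A_0b}{\Gamma(1-s)}\,|x_n|^{-s}\,\one_{\{x_n<0\}} .
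\end{equation}
Any half-space solution takes this form in suitable coordinates, which we call \emph{adapted}. The change of coordinates rotates $a$, and all our estimates are uniform with respect to this rotation.

\begin{lemma}\label{lem:symb}
Let $\xi'\ne0$, $b\in\R^p\setminus\{0\}$ and $(Y,z)\in\C^p\times\C$. If $(i\theta\cdot\xi)^sa(\theta)Y=z\,\theta_n^s\,a(\theta)b$ for all $\theta\in S^+$, then $Y=0$ and $z=0$.
\end{lemma}

\begin{proof}
Both $b\cdot aY$ and $(i\theta\cdot\xi)^s\,b\cdot aY$ are analytic on $S^+$. The hyperplane $\xi^\perp$ cuts $S^+$, and $s$ is not an integer, so $b\cdot aY\equiv0$. Thus $z\,b\cdot ab\equiv0$. This gives $z=0$, and then $Y=0$.
\end{proof}

\subsection{Quasi-minimizers. Regularity and blow-up}

Let $v$ be a quasi-minimizer. We only consider radii with $\omega r^\sigma\le\frac12$. In \eqref{qm}, we may then replace $V_v(\phi)$ on both sides by any upper bound. Changing $\phi$ into $t\phi$ and optimizing in $t$, we get
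\begin{equation}\label{first}
|\langle Av-f,\phi\rangle|\le\tfrac32\,E(\phi)^{1/2}\,|\Om_\phi\setminus\Om_v|^{1/2}.
\end{equation}
In particular, $|\langle Av,\psi(\frac{\cdot-x}{r})\rangle|\le C_\psi r^{n-s}$ for every test function $\psi$. So $Av$ belongs locally to $B^{-s}_{\infty,\infty}$, and $v\in C^s_{\rm loc}(D)$ by ellipticity.

Multiplying $v$ by a cut-off only adds a smooth function to $f$ in a smaller domain. \emph{From now on, we assume that $[v]_{C^s(\R^n)}<\infty$.} Base points stay in a compact subset of $D$, and constants may depend on this subset and on $v$. If $x\in\pa\Om_v$, then $|v_{x,r}(y)|\le C|y|^s$. Moreover, $v_{x,r}$ satisfies \eqref{qm} in any fixed ball for small $r$, with a source of size $O(r^s)$ in $C^1$ and an error factor $O(r^\sigma)$. By \eqref{loc} and \eqref{first}, $v_{x,r}$ is bounded in $H^s_{\rm loc}$.

\begin{lemma}\label{lem:nondeg}
There is $c>0$ such that, if $r\le c$ and $|v|\le cr^s$ in $B_r(x)$, then $v=0$ in $B_{r/2}(x)$.
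\end{lemma}

\begin{proof}
Let $u=v_{x,r}$, $\rho_k=\frac12+2^{-k-1}$ and $y_k=\int_{B_{\rho_k}}|u|$. Let $\eta$ be a cut-off between $B_{\rho_{k+1}}$ and $B_{\rho_k}$. Since $|u(y)|\le C(1+|y|^s)$, \eqref{loc} and \eqref{first} give $E(\eta u)\le C4^ky_k$. The choice $\phi=-\eta u$ in \eqref{qm} gives $|\Om_u\cap B_{\rho_{k+1}}|\le3E(\eta u)$. By the H\"older and Sobolev inequalities, $y_{k+1}\le C(4^ky_k)^{1+s/n}$. Hence $y_k\to0$ if $y_0$ is small.
\end{proof}

Consequently, there is $c_0\in(0,1)$ such that every $u=v_{x,r}$, with $x\in\pa\Om_v$ and $r$ small, has an \emph{inner ball} $B^*\subset B_1$. This is a ball of radius $c_0$ on which $|u|\ge c_0$ and $\operatorname{dist}(\cdot,\pa\Om_u)\ge c_0$. Thus $\pa\Om_v$ is porous in $\R^n$. By the standard counting estimate for porous sets, there is $\gamma_0>0$ such that, for $\rho\le t$ small,
\begin{equation}\label{count}
\text{a $\rho$-separated subset of $\pa\Om_v\cap B_t(x)$ has at most $C(t/\rho)^{n-\gamma_0}$ points.}
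\end{equation}

\begin{proposition}\label{prop:blow}
Let $x_k\in\pa\Om_v$ and $r_k\to0$. Along a subsequence, $u_k=v_{x_k,r_k}$ converges locally uniformly to some $u$, and:
\begin{enumerate}
\item $\one_{\Om_{u_k}}\to\one_{\Om_u}$ in $L^1_{\rm loc}$, $0\in\pa\Om_u$ and $|\pa\Om_u|=0$.
\item $u$ is a global minimizer.
\item Interior points of $\{u=0\}$ accumulate at every point of $\pa\Om_u$.
\item If $u=b(x\cdot\nu)^s_+/\Gamma(1+s)$, then $A(\nu)b\cdot b=1$.
\end{enumerate}
\end{proposition}

\begin{proof}
By Lemma \ref{lem:nondeg}, $u_k$ vanishes for large $k$ on any compact subset of the interior of $\{u=0\}$, and $\pa\Om_u$ is porous. Item 1 follows.

Inequality \eqref{first} passes to the weak limit. Then \eqref{loc} shows that $E(\eta u_k)\to E(\eta u)$, so $u_k\to u$ in $H^s_{\rm loc}$. Given $\phi$, we test $u_k$ with $\phi_k=\phi+\eta(u-u_k)$, where $\eta=1$ on the support of $\phi$. We have $\phi_k\to\phi$ in $H^s$ and $\limsup V_{u_k}(\phi_k)\le V_u(\phi)$, whence item 2.

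If item 3 failed at a point, then \eqref{first} would give $Au=0$ nearby. So $u$ would be smooth there, against Lemma \ref{lem:nondeg}.

For item 4, take $\nu=e_n$ and $\lambda=A_0b\cdot b$. We test $u$ with $\phi=\eta\,(u(\cdot-te_n)-u)$, where $\eta=\eta(x')$ near $\pa H$. By \eqref{loc}, \eqref{rem} and \eqref{AU},
\[
E(\phi)=\lambda|t|\int_{\pa H}\eta^2+o(t),\qquad \langle Au,\phi\rangle=\lambda\min(t,0)\int_{\pa H}\eta .
\]
Letting $t\to0^\pm$, we obtain $\lambda\int\eta^2\ge|\{\eta=1\}|$ and $\lambda\int(2\eta-\eta^2)\le|\{\eta\ne0\}|$, with integrals and measures taken on $\pa H$. When $\eta$ tends to an indicator function, this yields $\lambda=1$.
\end{proof}

\section{Smoothness of flat boundaries}\label{sec:flat}

In this section we prove Theorem \ref{th:flat}. Fix $0<\alpha<\min(s,\sigma/2)$, and set $\Delta(u,U)=|u-U|+|\one_{\Om_u}-\one_{\Om_U}|$. For $x\in\pa\Om_v$, define
\[
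\beta(x,r)=\inf_U\int_{B_1}\Delta(v_{x,r},U),\qquad \cE(x,r)=r^\alpha+\sum_{j\ge0}2^{-j\alpha}\beta(x,2^jr),
\]
where $U$ ranges over half-space solutions. The function $\beta$ is bounded, and
\begin{equation}\label{incl}
\beta(z,t)\le(r/t)^{n+s}\beta(x,r)\quad\text{if }B_t(z)\subset B_r(x).
\end{equation}
We shall often use the following fact.
\begin{quote}
$(\ast)$ If two half-space solutions $U,U'$ are close enough to $v_{x,r}$ in $L^1(B^*)$, then their parameters $(\nu,b,c)$ are bounded, and they differ by at most $C\|U-U'\|_{L^1(B^*)}$.
\end{quote}
Indeed, such solutions satisfy $|U|\ge c_0/2$ on $B^*$, and their parameters lie in a compact set on which $(\nu,b,c)\mapsto U|_{B^*}$ is an injective immersion. Conversely, $\int_{B_R}\Delta(U,U')$ is at most $C_R$ times the distance between the parameters.

\begin{proposition}\label{prop:key}
For every $\tau>0$ there is $\delta>0$ such that $\cE(x,r)\le\delta$ implies $\beta(x,r)\le\tau\,\cE(x,r)$.
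\end{proposition}

We first show how Theorem \ref{th:flat} follows. Take $j$ large, and then $\eps_0$ small. By Lemma \ref{lem:nondeg} and \eqref{incl}, $\cE(x,2^{-j}r)$ is as small as we wish for all $x\in\pa\Om_v$ near $x_0$. Moreover,
\[
\cE(x,t)=\beta(x,t)+2^{-\alpha}\cE(x,2t)\le C\cE(x,2t).
\]
So Proposition \ref{prop:key} gives $\cE(x,t)\le\frac{2^{-\alpha}}{1-\tau}\cE(x,2t)$ whenever $\cE(x,2t)$ is small. Hence $\beta(x,t)\le Ct^{\alpha'}$ for any $\alpha'<\alpha$.

By $(\ast)$, the best approximations at dyadic scales converge to some $U_x$, whose hyperplane contains $x$, and
\[
\int_{B_1}\Delta\big(v_{x,t},(U_x)_{x,t}\big)\le Ct^{\alpha'} .
\]
Interpolation with the $C^s$ bound gives item 2. Comparing $U_x$ and $U_y$ at scale $2|x-y|$, we get $|\nu_x-\nu_y|\le C|x-y|^{\alpha'}$ and $|(x-y)\cdot\nu_x|\le C|x-y|^{1+\alpha'}$. By Whitney's extension theorem, $\pa\Om_v$ is locally contained in a $C^{1,\alpha'}$ graph. In a small cylinder around $x_0$, we have $v\ne0$ at the top and, by Lemma \ref{lem:nondeg}, $v=0$ at the bottom. So $\Om_v$ is the region above this graph. The flatness now holds with arbitrary precision at small scales, so the argument applies to every admissible $\alpha$. This proves the theorem.

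\medskip
The difficulty in Proposition \ref{prop:key} is that, without a Harnack inequality, the free boundary might oscillate at scales which are invisible in the linearized limit. We proceed as follows, with $\eps=\cE(x,r)$.
\begin{enumerate}
\item We calibrate half-space solutions line by line. This controls a defect of size $\eps^{1+\kappa}$, and shows that non-flat balls are rare at every scale.
\item We linearize, using variations which do not see the layer near the free boundary. This improves the approximation \emph{away} from $\pa\Om_v$.
\item We sum these interior improvements over all smaller scales.
\end{enumerate}

Throughout, $u=v_{x,r}$ and $\eps=\cE(x,r)$ is small. We let $U$ be optimal for $\beta(x,r)$, and we set $W=u-U$ and $\chi=\one_{\Om_u}-\one_{\Om_U}$. Then
\begin{equation}\label{growth}
\int_{B_R}\big(R^{-s}|W|+|\chi|\big)\le C\eps R^{n+\alpha}\qquad\text{for all }R\ge1 .
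\end{equation}
Indeed, as long as $2^{j\alpha}\eps$ is small, we compare the optimal solutions at consecutive scales $2^j$ by $(\ast)$ and sum a geometric series. For larger $R$ the bound is trivial. Passing to coordinates adapted to $U$ moves the origin by $o(1)$, which is harmless. Note also that $r^\sigma\le\eps^2$ and $r^s+r^{\sigma/2}=o(\eps)$.

\subsection{A calibration by lines}

For $\phi\in H^s$ with compact support, let $\cD(\phi)=E(\phi)+2\langle AU,\phi\rangle+V_U(\phi)$.

\begin{lemma}\label{lem:cal}
In adapted coordinates, $\cD(\phi)\ge\int_{\R^n}\mathsf e_\phi$, where
\[
\mathsf e_\phi=\int_{S^+}\Big|a^{1/2}\big(\pa_\theta^s(U+\phi)-\theta_n^s\,b\,\one_{\Om_{U+\phi}}\big)\Big|^2d\theta .
\]
In particular, $U$ is a global minimizer.
\end{lemma}

\begin{proof}
Consider a line of direction $\theta\in S^+$, parametrized so that it meets $H$ along $I=(0,\infty)$. Let $O$ be its intersection with $\Om_{U+\phi}$, and put $w=a^{1/2}\phi$ and $\mathsf c=\theta_n^sa^{1/2}b$. We have $2\int_{S^+}|\mathsf c|^2d\theta=1$. By \eqref{lines} and \eqref{AU}, $\cD(\phi)$ is twice the integral over all such lines of
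\[
\cD_1=\|\pa^sw\|_2^2+2\int_I\mathsf c\cdot\pa^sw+|\mathsf c|^2\int(\one_O-\one_I).
\]
It suffices to show that $\cD_1\ge\frac12\|\pa^sw-\mathsf c(\one_O-\one_I)\|_2^2$, and we may suppose $\mathsf c\ne0$.

Let $g=\mathsf c\cdot a^{1/2}(U+\phi)$ and $P=\{g>0\}\subset O$. We have $\int\pa^sw=0$ and $\pa^sg=\mathsf c\cdot\pa^sw+|\mathsf c|^2\one_I$. Expanding the square below, we obtain
\[
\cD_1=\|\pa^sw-\mathsf c(\one_P-\one_I)\|_2^2+\|\mathsf c(\one_O-\one_P)\|_2^2-2\int_{\{g\le0\}}\pa^sg .
\]
The last integral is nonpositive, because for all $y>0$,
\[
\int_{\{g\le0\}}\big(g(t)-g(t-y)\big)\,dt\le-\int g_-(t)\,dt+\int g_-(t-y)\,dt=0 .
\]
The triangle inequality concludes the proof.
\end{proof}

\begin{lemma}\label{lem:cacc}
Let $\kappa=\frac{s}{3(n+s)}$ and $R\ge1$. For small $\eps$, there is a cut-off $\zeta$ between $B_R$ and $B_{R+1}$ such that
\[
\int\mathsf e_{\zeta W}\le C_R\,\eps^{1+\kappa},\qquad\|\zeta W\|_{H^s}^2\le C_R\,\eps,\qquad \|\zeta W\|^2_{L^2}+\|\nabla'(\zeta W)\|^2_{H^{s-1}}=o(\eps).
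\]
\end{lemma}

\begin{proof}
Let $\mu=|\chi|+|W||x_n|^{-s}\one_{\{x_n<0\}}$. Denote by $\ell(x')$ the length of $\Om_u\cap(\{x'\}\times(-R-3,0))$. In $B_{R+1}\setminus H$ we have $|W|=|u|\le C\ell^s$. The integral of $|x_n|^{-s}$ over a set of length $\ell$ is at most $C\ell^{1-s}$. Thus $\int_{B_{R+1}}\mu\le C\eps$ by \eqref{growth}.

Let $\rho=\eps^\kappa$. We choose an annulus $\mathcal A\subset B_{R+1}\setminus B_R$ of width $\rho$ such that $\int_{\mathcal A}\mu\le C\rho\eps$. Let $\vartheta$ decrease from $\pi/2$ to $0$ across $\mathcal A$, with $|\nabla\vartheta|\le C/\rho$. Put $\eta=1-\cos\vartheta$ and $\zeta=\sin\vartheta$. Since $2\eta-\eta^2=\zeta^2$, \eqref{loc} gives
\[
2\langle AW,\eta W\rangle-E(\eta W)=E(\zeta W)-R_\zeta(W)-R_\eta(W).
\]
Interpolation with the $C^s$ bound gives $\|W\|_{L^\infty(B_{R+1})}\le C\eps^{3\kappa}$. So both remainders are $O(\eps^{1+\kappa})$, by \eqref{rem}.

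We now take $\phi=-\eta W$ in \eqref{qm}. We have $V_u(\phi)\le-\int_{\{\eta=1\}}\chi+\int_{\mathcal A}|\chi|$. The source and the right-hand side contribute $O(\eps^2\rho^{-2})$. Therefore
\[
E(\zeta W)+2\langle AU,\eta W\rangle+\int_{\{\eta=1\}}\chi\le C\eps^{1+\kappa}.
\]
By \eqref{AU}, $\cD(\zeta W)$ exceeds the left-hand side by at most $C\int_{\mathcal A}\mu$. Lemma \ref{lem:cal} gives the first estimate. The second one follows from $\int\mu\le C\eps$, and the $L^2$ estimate follows from the $L^1$ and $L^\infty$ bounds.

Finally, Plancherel's theorem, Lemma \ref{lem:symb} and homogeneity show that, for each $\delta>0$,
\[
\int_{|\xi'|\ge\delta|\xi|}|\xi|^{2s}|\widehat{\zeta W}|^2\le C_\delta\int\mathsf e_{\zeta W}.
\]
Hence $\|\nabla'(\zeta W)\|_{H^{s-1}}^2\le C\delta^2\eps+C_\delta\eps^{1+\kappa}$.
\end{proof}

In the next lemma and in paragraph \ref{ssec:sum}, points $z$ and radii $t$ are expressed in the variables of $u$. By \eqref{incl},
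\begin{equation}\label{crude}
\cE(z,t)\le Ct^{-n-s}\eps\qquad\text{for }z\in\pa\Om_u\cap\overline B_4,\ t\le1 .
\end{equation}

\begin{lemma}\label{lem:bad}
Let $\delta>0$, let $\eps$ be small depending on $\delta$, and let $t\le1$. In a $t$-separated subset of $\pa\Om_u\cap\overline B_4$, at most $C_\delta\,\eps^{1+\kappa}t^{-n}$ points $z$ satisfy $\cE(z,t)>\delta$.
\end{lemma}

\begin{proof}
We use Lemma \ref{lem:cacc} with $R=6$. It is enough to find $c>0$ such that the conditions $\eps\le c$ and $\int_{B_{t/c}(z)}\mathsf e_{\zeta W}\le ct^n$ imply $\cE(z,t)\le\delta$. Suppose that this fails along a sequence $c\to0$. Then $t\to0$ by \eqref{crude}.

The rescalings of $u$ and of $U+\zeta W$ around $(z,t)$ are bounded by $C|y|^s$. Along a subsequence they have a common limit $w$, to which Proposition \ref{prop:blow} applies. We may assume that the adapted frames and the vectors $b$ converge as well. The kernel of $\pa_\theta^{1+s}=\pa_\theta\pa_\theta^s$ decays with exponent $2+s$, so we can pass to the limit:
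\begin{equation}\label{rigid}
a(\theta)\big(\pa_\theta^{1+s}w-\theta_n^s\,b\,\pa_\theta\one_{\Om_w}\big)=0\qquad\text{for all }\theta\in S^+ .
\end{equation}

Let $y$ be an interior point of $\{w=0\}$. Differentiating \eqref{rigid} along $\theta$ at $y$, we get
\[
\int_0^\infty a(\theta)w(y-l\theta)\,l^{-2-s-j}\,dl=0\qquad\text{for all }j\ge0.
\]
By the Weierstrass theorem in the variable $1/l$, $a(\theta)w(y-l\theta)=0$ for all $l>0$. Now let $y$ vary in a small ball. For any $\bar y$ with $\bar y_n<y_n$, we find that $a(\theta)w(\bar y)=0$ for an open set of directions. By analyticity, $w(\bar y)=0$.

Such points $y$ accumulate at $0$, so $w=0$ outside $H$. None of them lies in $H$, because $0\in\pa\Om_w$. Thus $\Om_w=H$ up to a null set. By \eqref{rigid}, $a\,\pa_\theta^{1+s}(w-U)=0$. As $w-U$ vanishes outside $H$, we conclude that $w=U$. Then $\cE(z,t)\to0$ by dominated convergence, a contradiction.
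\end{proof}

\subsection{Linearization}

Let $\varphi$ be a scalar function and $S$ an antisymmetric matrix function. We take both smooth, compactly supported, and independent of $x_n$ near $\pa H$. Set
\[
Z=\varphi\,\pa_n+M,\qquad M=\tfrac12\pa_n\varphi\,I-\tfrac12A_0^{-1}\sum_{j=1}^nA_j\,\pa_j\varphi+A_0^{-1}S,\qquad\cB=AZ+Z^*A .
\]
The operator $\cB$ has order $2s$. Its principal symbol is
\[
\xi_n\sum_j\pa_j\varphi\,\pa_jA(\xi)-\pa_n\varphi\,A(\xi)+A(\xi)M+M^TA(\xi),
\]
and $M$ was chosen to make it vanish at $\xi=\pm e_n$. Hence, locally,
\begin{equation}\label{Bdec}
\cB=\sum_{j<n}\cB_j\pa_j+\cB_0,\qquad\text{with }\cB_0,\dots,\cB_{n-1}\text{ of order }2s-1 .
\end{equation}
In particular, $\cB U$ is continuous. It decays like $|x|^{-n-2s}$, and it equals $A(ZU)$ in $H$. The following Liouville lemma is proved in paragraph \ref{ssec:liou}.

\begin{lemma}\label{lem:liou}
Let $\Psi$ be a vector measure carried by $\overline H$, with $|\Psi|(B_R)\le CR^{n+s+\alpha}$ for $R\ge1$. Suppose that $A\Psi=0$ in $H$, and that $\int\cB U\cdot d\Psi=0$ for all $\varphi$ and $S$. Then $\Psi$ is a tangent vector at $U$ to the manifold of half-space solutions.
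\end{lemma}

We introduce the interior excess
\[
\beta^\circ(x,r)=\inf_{U'}\int_{\mathcal G}\Delta(v_{x,r},U'),\qquad\mathcal G=B_4\cap\{\operatorname{dist}(\cdot,\pa\Om_{v_{x,r}})\ge c_0/2\}.
\]

\begin{lemma}\label{lem:lin}
For every $\tau>0$ there is $\delta>0$ such that $\cE(x,r)\le\delta$ implies $\beta^\circ(x,r)\le\tau\,\cE(x,r)$.
\end{lemma}

\begin{proof}
Consider a sequence with $\eps\to0$. By \eqref{growth}, we may assume that $W/\eps$ converges weakly to a measure $\Psi$ with the growth required in Lemma \ref{lem:liou}. By Lemma \ref{lem:nondeg}, $W$ eventually vanishes on compact subsets of $\{x_n<0\}$. On compact subsets of $H$, we have $AW=O(r^s)=o(\eps)$. Hence $A\Psi=0$ in $H$, and the convergence is locally uniform away from $\pa H$.

We compare $u$ with $u_t=(I+tM)\,u(\cdot+t\varphi e_n)$. Changing variables in the double integral, we see that the left-hand side of \eqref{qm}, for $\phi=u_t-u$, equals
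\[
t\Big(\langle\cB u,u\rangle-\int_{\Om_u}\pa_n\varphi\Big)+O(t^2+|t|r^s).
\]
(The part of $u$ far from the supports of $\varphi$ and $S$ acts here as a smooth source.) This quantity is at least $-Cr^\sigma$. Taking $t=\pm r^{\sigma/2}$, we find that the bracket is $o(\eps)$. For the global minimizer $U$, the same bracket is zero. Moreover, $\chi=0$ on the support of $\pa_n\varphi$. Subtracting, we obtain
\[
2\langle\cB U,W\rangle+\langle\cB W,W\rangle=o(\eps).
\]
Apply Lemma \ref{lem:cacc} with $R$ large. By \eqref{Bdec},
\[
|\langle\cB W,W\rangle|\le C\|W\|_*^2+C\|\zeta W\|_{H^s}\big(\|\zeta W\|_{L^2}+\|\nabla'(\zeta W)\|_{H^{s-1}}\big)=o(\eps).
\]
Therefore $\int\cB U\cdot d\Psi=0$.

By Lemma \ref{lem:liou}, there are half-space solutions $U'$ with $U'=U+\eps\Psi+o(\eps)$, locally uniformly away from $\pa H$. The set $\mathcal G$ stays away from $\pa H$. So $\int_{\mathcal G}\Delta(u,U')=o(\eps)$.
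\end{proof}

\subsection{Summation over scales. Proof of Proposition \ref{prop:key}}\label{ssec:sum}

Let $X_j$ be a maximal $2^{-j}$-separated subset of $\pa\Om_u$. We claim that, for $z\in\pa\Om_u\cap\overline B_4$ and $i\ge0$,
\begin{equation}\label{tele}
2^{-in}\beta(z,2^{-i})\le C\sum_{l\ge i}\ \sum_{y\in X_l,\ |y-z|\le3\cdot2^{-i}}2^{-ln}\beta^\circ(y,2^{-l}).
\end{equation}
To each $y\in X_l$ we attach a half-space solution $U_{y,l}$. It is optimal for $\beta^\circ(y,2^{-l})$ if this number is small. Otherwise, it is any solution whose hyperplane contains $y$.

Fix $y_i\in X_i$ with $|y_i-z|\le2^{-i}$. For almost every $\bar y\in B_{2^{-i}}(z)$, there is $L\ge i$ such that $2^{-L-1}<\operatorname{dist}(\bar y,\pa\Om_u)\le2^{-L}$. Choose $y_l\in X_l$ with $|y_l-\bar y|\le2^{1-l}$ for $i<l\le L$. At the point $\bar y$, write
\[
u-U_{y_i,i}=(u-U_{y_L,L})+\sum_{l=i}^{L-1}\big(U_{y_{l+1},l+1}-U_{y_l,l}\big),
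\]
and similarly for the indicator functions.

The point $\bar y$ lies in the region $\mathcal G$ attached to $(y_L,2^{-L})$, which takes care of the first term. The inner ball of $(y_{l+1},2^{-l-1})$ lies in the regions $\mathcal G$ of both $(y_l,2^{-l})$ and $(y_{l+1},2^{-l-1})$. By $(\ast)$, the $l$-th difference, normalized at scale $2^{-l}$ and integrated over $B_{2^{1-l}}(y_l)$, is at most
\[
C2^{-ln}\big(\beta^\circ(y_l,2^{-l})+\beta^\circ(y_{l+1},2^{-l-1})\big).
\]
(This is trivial if one of the two numbers is not small.) Normalizing at the larger scale $2^{-i}$ only decreases it. Each point of $X_l$ occurs in a bounded number of pairs, so \eqref{tele} follows.

Choose $\gamma\in(0,\gamma_0)$ such that $1+\kappa':=(1+\kappa)(1-\gamma/\gamma_0)>1$. For $3\le\rho\le4$, set
\[
F_j(\rho)=2^{-jn}\sum_{z\in X_j\cap\overline B_\rho}\beta^\circ(z,2^{-j}),\qquad F(\rho)=\sum_{j\ge0}2^{j\gamma}F_j(\rho).
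\]
By \eqref{count}, $F$ is bounded. By \eqref{tele}, $\beta(0,1)\le CF(3)$.

Let $\tau$ and $\delta$ be as in Lemma \ref{lem:lin}. Given $\rho<\rho'$, let $i_0$ be the least integer with $3\cdot2^{-i_0}\le\rho'-\rho$. Lemma \ref{lem:lin} and \eqref{crude} yield
\[
\beta^\circ(z,2^{-j})\le\tau\sum_{i_0<i\le j}\beta(z,2^{-i})+\frac{C\tau\eps}{(\rho'-\rho)^{n+s}}+C\,\one_{\{\cE(z,2^{-j})>\delta\}} .
\]
We sum over $z\in X_j\cap\overline B_\rho$, using \eqref{tele}, \eqref{count} and Lemma \ref{lem:bad}:
\[
F_j(\rho)\le C\tau\sum_{0\le i\le j}2^{-(j-i)\gamma_0}\sum_{l\ge i}F_l(\rho')+\frac{C\tau\eps\,2^{-j\gamma_0}}{(\rho'-\rho)^{n+s}}+C_\delta\min\big(\eps^{1+\kappa},2^{-j\gamma_0}\big).
\]
Multiplying by $2^{j\gamma}$ and summing over $j$, we get
\[
F(\rho)\le C\tau F(\rho')+\frac{C\tau\eps}{(\rho'-\rho)^{n+s}}+C_\delta\,\eps^{1+\kappa'},
\]
with $C$ independent of $\tau$. If $C\tau\le\frac12$, the usual iteration over radii \cite[Lemma 6.1]{Gi} gives $F(3)\le C\tau\eps+C_\delta\eps^{1+\kappa'}$. Hence $\beta(0,1)\le C\tau\eps$ for small $\eps$. \qed

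\subsection{Proof of Lemma \ref{lem:liou}}\label{ssec:liou}

\emph{Step 1: a Green's formula.} Call $\Phi$ \emph{conormal} if it equals $(x_n)_+^{s-1}$ times a smooth function. We then write
\[
\Phi=\Phi_0(x')\frac{x_n^{s-1}}{\Gamma(s)}+\Phi_1(x')\frac{x_n^s}{\Gamma(1+s)}+\cdots,\qquad\cN\Phi:=A_0\Phi_1+\frac12\sum_{j<n}A_j\pa_j\Phi_0 .
\]
In one variable, a conormal function $h$ satisfies $\pa^sh=h_0\delta_0+Dh$, where $Dh$ is smooth on $[0,\infty)$ and $Dh(0)=h_1$. Hence, for compactly supported conormal $g$ and $h$,
\[
\int_0^\infty g\,(-\pa^2)^sh=g_0h_1+\int_0^\infty Dg\,Dh .
\]
On the line $(x',0)+t\theta$, the first two coefficients of $\Phi$ are $\theta_n^{s-1}\Phi_0$ and $\theta_n^s\Phi_1+s\theta_n^{s-1}\theta'\cdot\nabla\Phi_0$. Also, $dx=\theta_n\,dx'\,dt$. Integrating by means of \eqref{lines}, we obtain, for compactly supported conormal $\Phi$ and $\Upsilon$,
\begin{equation}\label{green}
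\int_H\Upsilon\cdot A\Phi=\int_{\pa H}\Upsilon_0\cdot\cN\Phi+2\int_{S^+}\int_HD_\theta\Upsilon\cdot a\,D_\theta\Phi .
\end{equation}
Fubini's theorem applies to the left-hand side because $|\pa_{-\theta}^s\pa_\theta^s\Phi|\le C\theta_n^{s-1}$ in $H$.

Now let $\Upsilon$ be conormal and satisfy the assumptions of the lemma. For $\Phi=ZU$, we have $\Phi_0=\varphi b$ and $\Phi_1=Mb$, so that $\cN\Phi=Sb$. We antisymmetrize \eqref{green}; the part of $\Upsilon$ far from the support of $\Phi$ does not contribute. This gives $\int_{\pa H}(\Upsilon_0\cdot Sb-\varphi\,b\cdot\cN\Upsilon)=0$, that is,
\begin{equation}\label{bc}
\Upsilon_0\text{ is parallel to }b,\qquad b\cdot\cN\Upsilon=0 .
\end{equation}

\emph{Step 2: nonzero tangential frequencies.} Let $\xi'\ne0$. Since $A$ is even, the function $\xi_n\mapsto|\xi|^{-2s}A(\xi)$ is smooth and positive definite on the circle $\R\cup\{\infty\}$. By the factorization theorem for positive matrix functions \cite{CG}, it equals $Q^*Q$, where $Q^{\pm1}$ are holomorphic in $\{\operatorname{Im}\xi_n<0\}$ and smooth up to this circle. With the normalization $Q(\infty)=A_0^{1/2}$, the factor $Q$ is unique and depends smoothly on $\xi'$. Thus $A=A_+^*A_+$, with $A_+=(i\xi_n+|\xi'|)^sQ$.

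Let $\psi\in C_c^\infty(\R^{n-1}\setminus\{0\})$ and $\Upsilon=\psi(D')\Psi$. By invariance under tangential translations, $\Upsilon$ satisfies the assumptions of the lemma. The distribution $A_+\Upsilon=(A_+^*)^{-1}A\Upsilon$ is supported both in $\{x_n\ge0\}$ and in $\{x_n\le0\}$. So it is a finite sum $\sum g_j(x')\,\delta_0^{(j)}(x_n)$, with smooth $g_j$. A top term with $j\ge1$ would give $\Upsilon$ a singularity $x_n^{s-1-j}$, which is impossible for a measure. Hence $\Upsilon$ is conormal, and $\Upsilon=P(D',x_n)\Upsilon_0$. Here $P(\xi',\cdot)$ is the convolution kernel of $A_+^{-1}A_0^{1/2}$ in the variable $x_n$. It is conormal and rapidly decreasing.

Apply \eqref{green}, per unit area, to $\Phi=e^{i\xi'\cdot x'}P(\xi',x_n)b$ and its conjugate. As $A\Phi=0$ in $H$, we get
\[
q(\xi'):=-e^{-i\xi'\cdot x'}\,b\cdot\cN\Phi=2\int_{S^+}\int_0^\infty|a^{1/2}D_\theta\Phi|^2\,dx_n\,d\theta .
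\]
If $q(\xi')$ were zero, we would have $a\,\pa_\theta^s\Phi=\theta_n^s\,ab\,e^{i\xi'\cdot x'}\delta_0(x_n)$, against Lemma \ref{lem:symb}. So $q$ is smooth and positive. By \eqref{bc}, $\Upsilon_0=hb$ with $q(D')h=0$. Therefore $\Upsilon=0$.

\emph{Step 3: conclusion.} By Step 2, $\Psi=\sum_\mu(x')^\mu\Psi_\mu(x_n)$ is a polynomial in $x'$. A coefficient of top degree is an iterated tangential difference of $\Psi$. It therefore solves $(-\pa_n^2)^s\Psi_\mu=0$ for $x_n>0$. Applying $\pa_{-e_n}^{1-s}$, which the growth condition allows, we see that $\pa_{e_n}^{1+s}\Psi_\mu$ is supported at $0$. As $\Psi_\mu$ is a measure, it is a combination of $(x_n)_+^{s-1}$ and $(x_n)_+^s$.

The growth condition forces $|\mu|\le1$, and it excludes $(x_n)_+^s$ when $|\mu|=1$. By \eqref{lines}, constant vectors times $x_j(x_n)_+^{s-1}$ solve the equation in $H$. We subtract these terms and argue in the same way with what remains. In the end,
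\[
\Psi=\Psi_0(x')\frac{(x_n)_+^{s-1}}{\Gamma(s)}+\Psi_1\frac{(x_n)_+^s}{\Gamma(1+s)},
\]
with $\Psi_0$ affine and $\Psi_1$ constant. By \eqref{bc}, $\Psi_0=(x'\cdot\dot\nu-\dot c)\,b$ and $\Psi_1=\dot b$, where
\[
2A_0b\cdot\dot b+\sum_{j<n}\dot\nu_j\,A_jb\cdot b=0 .
\]
This is exactly the linearization of the constraint $A(\nu)b\cdot b=1$. \qed

\section{One-sided points by a weighted inequality}\label{sec:side}

We now prove Theorem \ref{th:side}, so $A$ is given by \eqref{dtn}. The idea is to test the equation with $N^{-1}u$, where
\[
N(x)=x\otimes x+5\,x^\perp\otimes x^\perp .
\]
The resulting quadratic form is indefinite. However, it has at most two negative directions at each radial frequency, and either of the assumptions (a) and (b) removes them.

\subsection{The quadratic form}

For a field $Y:\R^2\setminus\{0\}\to\C^2$ of the frequency variable $\xi$, let
\[
\cQ(Y)=\Re\int\Big(\overline{\dv(AY)}\,\dv Y+5\,\overline{\curl(AY)}\,\curl Y\Big)\,d\xi .
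\]
Denote by $G$ the kernel of $A^{-1}$. It is even, smooth away from $0$, and homogeneous of degree $-1$. To $h\in C_c^\infty(\R^2\setminus\{0\},\R^2)$ we associate a field $Y$ in one of two ways:
\begin{equation}\label{twoY}
\begin{aligned}
&\text{(a)}\quad Y=\hat h,&&\cQ(Y)=\langle A(Nh),h\rangle;\\
&\text{(b)}\quad Y=A^{-1}\big(\hat h-\hat h(0)\big),&&\cQ(Y)=\iint h(x)\cdot\big(G(x-y)-G(y)\big)N(y)h(y)\,dx\,dy .
\end{aligned}
\end{equation}
The formulas for $\cQ(Y)$ follow from integration by parts and Plancherel's theorem. By density, they extend to all $h$ with compact support in $\R^2\setminus\{0\}$ that belong to $H^{1/2}$ in case (a), and to $H^{-1/2}$ in case (b).

We use polar coordinates in $\xi$, with the angle $\phi$ measured from the $\xi_2$ axis, and we write $Y=|\xi|^{-1/2}(L\,e_r+iT\,e_\phi)$. Let $Y_k(\tau)\in\C^2$ be the coefficient of $(L,T)$ along $e^{ik\phi}|\xi|^{i\tau}$. Put $\mathsf p=\frac12+i\tau$ and $\mathsf q=\frac32+i\tau$. Such a mode contributes
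\[
\Re\Big[\overline{(2\mathsf qL-kT)}(\mathsf pL-kT)+5\,\overline{(\mathsf qT-2kL)}(\mathsf pT-kL)\Big]
\]
to $\cQ$. Hence, with $\mathsf c=\frac34+\tau^2$,
\[
\cQ(Y)=\int_\R q_\tau(Y(\tau))\,d\tau,\qquad q_\tau(Y)=\sum_{k\in\mathbb Z}\overline{Y_k}\cdot\mathsf F_kY_k,\qquad
\mathsf F_k=\begin{pmatrix}10k^2+2\mathsf c&-k(8+6i\tau)\\-k(8-6i\tau)&k^2+5\mathsf c\end{pmatrix}.
\]
The form $q_\tau$ is defined on the space $\mathfrak h$ of sequences with $\sum(1+k^2)|Y_k|^2<\infty$.

Suppose that $h$ is supported in $\{x_2\ge0\}$ in case (a), and in $\{x_2\le0\}$ in case (b). Then $\hat h(0,\cdot)$ is the Fourier transform of a distribution carried by a half-line. For real $t\neq0$, we have
\begin{align*}
\int_0^\infty e^{\mp iyt}\,y^{-\frac12-i\tau}dy&=\Gamma(\tfrac12-i\tau)(\pm it)^{-\frac12+i\tau},\\
\int_0^\infty(e^{\mp iyt}-1)\,y^{-\frac32-i\tau}dy&=\Gamma(-\tfrac12-i\tau)(\pm it)^{\frac12+i\tau}.
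\end{align*}
So, in both cases, the Mellin transforms of $Y$ along the rays $\phi=0$ and $\phi=\pi$ differ by a purely imaginary factor. In other words,
\begin{equation}\label{constr}
\sum_k\epsilon_kY_k(\tau)=0,\qquad\epsilon_k=\frac{(-1)^k+i\varrho}{\sqrt{1+\varrho^2}},
\end{equation}
where $\varrho=\pm e^{\pm\pi\tau}$, with signs that depend only on the case. The essential point is that $|\epsilon_k|=1$ for all $k$.

\subsection{Positivity}

\begin{lemma}\label{lem:pos}
The form $q_\tau$ is nonnegative on the subspace of $\mathfrak h$ defined by \eqref{constr}. It is coercive there for $\tau\ne0$, locally uniformly in $\tau$. For $\tau=0$, its null space there has complex dimension $2$.
\end{lemma}

\begin{proof}
One computes $\det\mathsf F_k=10\,\mathsf P(k^2)$, where
\[
\mathsf P(y)=\big(y-\tfrac14\big)\big(y-\tfrac94\big)+\tau^2\big(\tfrac85y+\tfrac32+\tau^2\big).
\]
Hence $\mathsf F_k\ge c(1+k^2)$ for $k\ne\pm1$, locally uniformly in $\tau$. Only two modes are left, so the coercivity statement will follow from positive definiteness by compactness.

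If $\mathsf P(1)>0$, there is nothing more to prove. If $\mathsf P(1)=0$, then $q_\tau\ge0$, and the kernels of $\mathsf F_{\pm1}$ are spanned by vectors $(L,\pm T)$ with $LT\ne0$. These two vectors are independent, so no nonzero null sequence satisfies \eqref{constr}.

Suppose now that $\mathsf P(1)<0$. Then $q_\tau$ is nondegenerate on $\mathfrak h$, with index $2$. The subspace \eqref{constr} is the $q_\tau$-orthogonal of the plane
\[
\mathcal K=\big\{(\overline{\epsilon_k}\,\mathsf F_k^{-1}z)_k\ :\ z\in\C^2\big\}.
\]
On $\mathcal K$, the form is given by the matrix $\mathsf S=\sum_k\mathsf F_k^{-1}$. By parity in $k$, this matrix is diagonal. Its diagonal entries are positive multiples of $\sum_k(k^2+d)/\mathsf P(k^2)$, with $d=5\mathsf c$ and $d=\mathsf c/5$.

Write $\mathsf P(y)=(y-y_1^2)(y-y_2^2)$. We have $\frac12\le y_1<1<y_2\le\frac32$, and the outer inequalities are equalities exactly when $\tau=0$. Since $\sum_k(k^2-y^2)^{-1}=-\pi\cot(\pi y)/y$,
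\[
\sum_k\frac{k^2+d}{\mathsf P(k^2)}=\frac{\pi}{y_2^2-y_1^2}\Big(\frac{y_1^2+d}{y_1}\cot\pi y_1-\frac{y_2^2+d}{y_2}\cot\pi y_2\Big).
\]
For $\tau\ne0$, we have $\cot\pi y_1<0<\cot\pi y_2$, so $\mathsf S$ is negative definite. Then $\mathcal K$ exhausts the index, and $q_\tau$ is positive definite on its orthogonal. For $\tau=0$, we have $\mathsf S=0$. Then $\mathcal K$ is a maximal isotropic subspace, and $q_0$ is nonnegative on its orthogonal, with null space $\mathcal K$.
\end{proof}

\subsection{Proof of Theorem \ref{th:side}}

Testing the equation with truncations $(|u|-\delta)_+\,u/|u|$, we obtain
\begin{equation}\label{outer}
\langle Au,Mu\rangle=0
\end{equation}
for every smooth compactly supported matrix function $M$. By \eqref{loc}, the rescalings $u_{0,r}$, $r>0$, are bounded in $H^{1/2}_{\rm loc}$. Their limit points satisfy the same assumptions as $u$.

\emph{Step 1: a bound on $\cQ$.} Set $h=N^{-1}u$ in case (a), and $h=N^{-1}Au$ in case (b). Let $\zeta_j=\zeta_0(2^{-j}|x|)$ be a dyadic partition of unity, and let $\eta_J=\sum_{|j|\le J}\zeta_j$. Denote by $Y^J$ the field associated with $\eta_Jh$. By \eqref{twoY}, $\cQ(Y^J)=\sum_{|j|,|l|\le J}c_{jl}$, where
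\[
\text{(a)}\quad c_{jl}=\langle A(\zeta_lu),\zeta_jh\rangle,\qquad\text{(b)}\quad c_{jl}=\iint(\zeta_jh)(x)\cdot\big(G(x-y)-G(y)\big)(\zeta_lAu)(y)\,dx\,dy .
\]
By scaling and the homogeneity of the kernels, $|c_{jl}|\le C2^{-|j-l|/2}$.

In both cases, $\sum_lc_{jl}=\langle Au,\zeta_jN^{-1}u\rangle$, which vanishes by \eqref{outer}. In case (b), we use here the representation $u(x)=\sum_l\int(G(x-y)-G(y))(\zeta_lAu)(y)\,dy$. It holds because the difference of the two sides is annihilated by $A$, and its averages on $B_R$ are $O(R^{1/2})$ for all $R>0$. Consequently,
\begin{equation}\label{Qbound}
\cQ(Y^J)=-\sum_{|j|\le J<|l|}c_{jl}\le C\qquad\text{for all }J .
\end{equation}

\emph{Step 2: homogeneity.} Let $\mathsf d=\frac32$ in case (a), and $\mathsf d=\frac52$ in case (b). Let $h_k(t)\in\C^2$, with $t=\log|x|$, be the $k$-th angular coefficient of $|x|^{\mathsf d}h$ in the polar frame. The Fourier transform maps $|x|^{-\mathsf d-i\tau}e^{ij\phi}$ to $|\xi|^{\mathsf d-2+i\tau}e^{ij\phi}$ times the factor
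\[
i^{-|j|}\,2^{1-\mathsf d-i\tau}\;\Gamma\Big(\frac{|j|+2-\mathsf d-i\tau}2\Big)\Big/\Gamma\Big(\frac{|j|+\mathsf d+i\tau}2\Big),
\]
which is finite and nonzero. Hence
\[
Y_k^J(\tau)=\Theta_k(\tau)\,\widehat{\eta_Jh_k}(-\tau),
\]
with invertible matrices $\Theta_k(\tau)$ that depend continuously on $\tau$.

Let $\hat\psi\in C_c^\infty(\R\setminus\{0\})$. By \eqref{Qbound} and Lemma \ref{lem:pos}, $\psi*(\eta_Jh_k)$ is bounded in $L^2(\R)$ uniformly in $J$. So $\psi*h_k\in L^2(\R)$. Rescaling $u$ amounts to translating $h_k$. Therefore the coefficients $h_k$ of any limit point of $u_{0,r}$ are bounded distributions with spectrum in $\{0\}$. They are constant, which means that the limit is homogeneous of degree $\frac12$.

\emph{Step 3: homogeneous solutions.} Suppose that $u$ is homogeneous. Then $Y^J(\tau)=\hat\eta_J(-\tau)\,Y^u(\tau)$, where $Y^u(\tau)=(\Theta_k(\tau)h_k)_k$. We have $|\hat\eta_J(\tau)|\ge cJ$ for $|\tau|\le c/J$. So \eqref{Qbound} provides $\tau_J\to0$ such that $Y^u(\tau_J)$ satisfies \eqref{constr} and $q_{\tau_J}(Y^u(\tau_J))\to0$. This sequence is bounded in $\mathfrak h$, and it converges weakly to $Y^u(0)$. By Lemma \ref{lem:pos}, $Y^u(0)\in\mathcal K$.

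The functions $b(x_2)_+^{1/2}$, $b\in\R^2$, satisfy both (a) and (b), so their images lie in $\mathcal K$ as well. The linear map $u\mapsto Y^u(0)$ is injective on complex-valued homogeneous functions, and $\mathcal K$ has dimension $2$. Hence these images span $\mathcal K$, and $u=b(x_2)_+^{1/2}$. \qed

\section{Optimal slip patterns}\label{sec:main}

It remains to prove Theorem \ref{th:main}.

\subsection{Existence and quasi-minimality}

We minimize $\mathcal F(v)=\langle Av,v\rangle-2\int_\T e\cdot v$ among the functions $v\in H^{1/2}(\T,\R^2)$ with $|\Om_v|\le m$. These functions vanish on a set of measure at least $|\T|-m$, so $\mathcal F$ is coercive on them. The constraint is preserved by a.e.\ convergence. Hence a minimizer $v$ exists.

If $|\Om_v|<m$, all variations with small support are allowed, and $Av=e$ on $\T$. This is impossible, since $Av$ has mean zero. Thus $|\Om_v|=m$. It follows that \eqref{pb} has a solution, and that every solution agrees a.e.\ with $\Om_v$ for such a minimizer $v$.

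To remove the constraint, we restore the area by a diffeomorphism, in the spirit of \cite{AAC}. Choose a smooth periodic field $X$ with $\int_{\Om_v}\dv X=1$, and let $\Lambda_t$ be its flow. By a change of variables in the kernel,
\[
\mathcal F(w\circ\Lambda_{-t})=\mathcal F(w)+t\,\mathcal F_1(w)+O(t^2),
\]
uniformly on bounded subsets of $H^{1/2}$, and $\mathcal F_1$ is Lipschitz on such subsets. Set $\lambda=-\mathcal F_1(v)$.

Let $\phi$ be supported in a small ball $B_r$, with $E(\phi)\le1$, and write $V=V_v(\phi)=O(r^2)$. Then $(v+\phi)\circ\Lambda_{-t}$ is admissible for some $t=-V(1+O(r^2))$. The energy of $\phi$ on $\T$ equals $(1+O(r^3))E(\phi)$. Therefore
\begin{equation}\label{pen}
2\langle Av-e,\phi\rangle+E(\phi)+\lambda V\ge-Cr^3E(\phi)-C|V|\big(r^2+E(\phi)^{1/2}\big).
\end{equation}

We claim that $\lambda>0$. Suppose not. We have $V_v(t\phi)\ge0$ for all but countably many $t$, since the sets $\{v=-t\phi\ne0\}$ are disjoint. So \eqref{pen} gives $2t\langle Av-e,\phi\rangle+Ct^2E(\phi)\ge-Cr^4$ whenever $t^2E(\phi)\le1$. Hence $|\langle Av-e,\phi\rangle|\le Cr^2E(\phi)^{1/2}$. For $\phi=\psi(\frac{\cdot-x}r)$, the right-hand side is $O(r^{5/2})$. The mollifications of $Av-e$ thus tend to zero, and again $Av=e$, a contradiction.

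Since $|V|E(\phi)^{1/2}\le r|V|+\pi rE(\phi)$, the right-hand side of \eqref{pen} is at least $-Cr(E(\phi)+|V|)$. By homogeneity, \eqref{pen} also gives $|\langle Av-e,\phi\rangle|\le CrE(\phi)^{1/2}$ for all $\phi$ supported in $B_r$. So the left-hand side of \eqref{pen} is nonnegative when $E(\phi)>1$ and $r$ is small. We conclude that $v/\sqrt\lambda$ is a quasi-minimizer in $\R^2$, with $\sigma=1$.

\subsection{Regularity of the boundary}

Item 1 now follows from Theorem \ref{th:flat}. Let $\Sigma$ be the set of points of $\pa\Om$ at which no blow-up of $v/\sqrt\lambda$ is a half-space solution. Theorem \ref{th:flat} shows that $\Sigma$ is closed, and it gives item 2. Indeed, $\pa_\nu^{1/2}v=\sqrt\lambda\,b/\Gamma(\frac32)$ and $|b|^2+(b\cdot\nu)^2=1$, so the constant in \eqref{opt} equals $4\lambda/\pi$.

Under the assumption of item 3, some blow-up $u$ at $x$ either vanishes on a half-plane, or is nonzero almost everywhere on a half-plane. The boundary of this half-plane contains $0$. In the second case, $Au=0$ on the half-plane by \eqref{first}. By Theorem \ref{th:side} and Proposition \ref{prop:blow}, the blow-ups of $u$ at $0$ are half-space solutions. They are also blow-ups of $v/\sqrt\lambda$ at $x$, by a diagonal argument. Hence $x\notin\Sigma$.

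Suppose that the porosity fails, with $c=1/k$, for some balls $B_{r_k}(x_k)$. Let $u$ be a limit of the corresponding rescalings $u_k$ of $v/\sqrt\lambda$. By Proposition \ref{prop:blow}, the set $\{u=0\}$ has an interior point in $B_{1/4}$. The largest disc around this point on which $u$ vanishes touches $\pa\Om_u$ at some $y\in B_{1/2}$. As above, a blow-up of $u$ at $y$ is a half-space solution $U$.

Fix $t<\frac14$ such that $|u_{y,t}-U|\le\eps_0/2$ in $B_2$. For large $k$, Theorem \ref{th:flat} applies at every point of $\pa\Om_{u_k}\cap B_t(y)$. Moreover, $\pa\Om_{u_k}$ meets $B_{t/2}(y)$, by Lemma \ref{lem:nondeg}. This contradicts the choice of the balls.

Finally, by Proposition \ref{prop:blow}, $\Om$ has neither density $0$ nor density $1$ at any point of $\pa\Om$. If $\Om$ has finite perimeter, Federer's theorem then shows that $\mathcal H^1$-almost every point of $\pa\Om$ lies in the reduced boundary. Item 3 applies at such points. \qed

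\begin{thebibliography}{99}
\bibitem{AAC} N. Aguilera, H. W. Alt, L. A. Caffarelli, \emph{An optimization problem with volume constraint}, SIAM J. Control Optim. 24 (1986).
\bibitem{AC} H. W. Alt, L. A. Caffarelli, \emph{Existence and regularity for a minimum problem with free boundary}, J. Reine Angew. Math. 325 (1981).
\bibitem{BDG} M. Bonnivard, A.-L. Dalibard, D. G\'erard-Varet, \emph{Computation of the effective slip of rough hydrophobic surfaces via homogenization}, arXiv:1301.4067.
\bibitem{CRS} L. A. Caffarelli, J.-M. Roquejoffre, Y. Sire, \emph{Variational problems with free boundaries for the fractional Laplacian}, J. Eur. Math. Soc. 12 (2010).
\bibitem{CG} K. Clancey, I. Gohberg, \emph{Factorization of Matrix Functions and Singular Integral Operators}, Birkh\"auser, 1981.
\bibitem{DG} A.-L. Dalibard, D. G\'erard-Varet, \emph{On shape optimization problems involving the fractional laplacian}, arXiv:1202.4920.
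\bibitem{DHN} G. De Philippis, J. Hirsch, M. Nahon, \emph{Optimal regularity for vectorial, higher order and non-minimizing Bernoulli problems}, arXiv:2609.12180.
\bibitem{DR} D. De Silva, J.-M. Roquejoffre, \emph{Regularity in a one-phase free boundary problem for the fractional Laplacian}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 29 (2012).
\bibitem{DT} D. De Silva, G. Tortone, \emph{A vectorial problem with thin free boundary}, arXiv:2010.05782.
\bibitem{FBV} F. Feuillebois, M. Z. Bazant, O. I. Vinogradova, \emph{Effective slip over superhydrophobic surfaces in thin channels}, arXiv:0808.1393.
\bibitem{GR} H. Gao, J. R. Rice, \emph{Shear stress intensity factors for a planar crack with slightly curved front}, J. Appl. Mech. 53 (1986).
\bibitem{Gi} E. Giusti, \emph{Direct Methods in the Calculus of Variations}, World Scientific, 2003.
\bibitem{Gr} G. Grubb, \emph{Green's formula and a Dirichlet-to-Neumann operator for fractional-order pseudodifferential operators}, Comm. Partial Differential Equations 43 (2018).
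\bibitem{KMS} V. A. Kozlov, V. G. Maz'ya, C. Schwab, \emph{On singularities of solutions to the Dirichlet problem of hydrodynamics near the vertex of a cone}, J. Reine Angew. Math. 456 (1994).
\bibitem{LN} J. Lamboley, M. Nahon, \emph{Boundary regularity of a fourth order Alt--Caffarelli problem and applications to the minimization of the critical buckling load}, preprint (2025).
\bibitem{LM} G. Luo, V. G. Maz'ya, \emph{Wiener type regularity of a boundary point for the 3D Lam\'e system}, arXiv:0901.3186.
\bibitem{Ph} J. R. Philip, \emph{Flows satisfying mixed no-slip and no-shear conditions}, Z. Angew. Math. Phys. 23 (1972).
\bibitem{Pi} O. Pironneau, \emph{On optimum profiles in Stokes flow}, J. Fluid Mech. 59 (1973).
\bibitem{RW} X. Ros-Oton, M. Weidner, \emph{Improvement of flatness for nonlocal free boundary problems}, arXiv:2404.15975.
\bibitem{To} G. Tortone, \emph{Regularity of shape optimizers for some spectral fractional problems}, arXiv:2104.12095.
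\end{thebibliography}

\end{document}
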